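# Compress-and-forward is not optimal: a disproof of the Ahlswede–Han conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ahlswede and Han conjectured in 1983 that compress-and-forward achieves the capacity of every channel whose i.i.d. state is described to the receiver over a rate-limited link. We disprove the conjecture. On explicit binary-input channels, the conjectured formula is an arbitrarily small fraction of the link rate, while the capacity is arbitrarily close to the link rate. The additive gap is also unbounded. We then show that the capacity of Cover's symmetric relay channel, including every nontrivial binary symmetric and Gaussian instance, has slope exactly one at zero link rate. Consequently, on one fixed binary relay channel, no finite-letter extension of the Cover–El Gamal lower bound equals the capacity function.

## 1. The problem and the results

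Logarithms are natural, except in the binary entropy function $h_2$, which is in bits.

A *primitive relay channel* is a memoryless channel $p(y,s|x)$. The receiver observes $Y$. A relay observes $S$ and has a noiseless link of rate $R_0$ to the receiver. Write $C(R_0)$ for the capacity and $C_0=C(0)$. The cut-set bound gives $C(R_0)\le C_0+R_0$. We consider two classes:

- **State channels** [1]: $p(y,s|x)=p(s)p(y|x,s)$.
- **Symmetric channels** [2]: $p(y,s|x)=W(y|x)W(s|x)$.

The compress-and-forward theorem [3, 4] states that
$$
C(R_0)\ge R_{\rm CF}(R_0):=\sup\{I(X;Y,U|Q):\ I(S;U|Y,Q)\le R_0\},\tag{1}
$$
where the supremum is over $p(q)p(x|q)p(u|s,q)$.

**Conjecture** (Ahlswede and Han [1, Section V]; see also [5, Section 8]). *For every finite state channel,*
$$
C(R_0)=\max_{p(x)p(u|s)}\{I(X;Y|U):\ I(S;U|Y)\le R_0\}.
$$

The right side is (1) with $Q$ constant.

### Previous results

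The conjecture has been proved in three cases:

- when $S$ is a function of $(X,Y)$, by Cover and Kim [5];
- for modulo-additive channels whose input ranges over the whole group, by Aleksic, Razaghi and Yu [6];
- for a class of erasure channels, by Tandon and Ulukus [7].

The general upper bound of [7] was improved by El Gamal, Gohari and Nair [8]. To my knowledge, no rate above (1) was known for any finite state channel.

For finite symmetric channels, Zhang [9] proved that $C(R_0)<C_0+R_0$ for all $R_0>0$. Quantitative upper bounds, including Gaussian ones, appear in [8, 10, 11]. The standard lower bound is (1).

For general relay channels, the benchmark lower bound combines partial decoding with compression [3, Theorem 7]. It is tight on some channels where neither ingredient alone is [12]. Linear relaying can beat the Gaussian evaluations of decode-and-forward and compress-and-forward [13]. Shiu [14] recently refuted a proposed capacity formula using partial decode-and-forward, which lies within the benchmark.

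### New results

To treat the known bounds together, define
$$
\bar R(R_0)=\sup_{p(a,x)p(u|s,a)}\min\left\{\begin{array}{l}I(A;S)+I(X;Y,U|A),\\ I(X;Y)+R_0-I(S;U|X,Y,A)\end{array}\right\}.\tag{2}
$$
Taking $A=Q$ shows that $\bar R$ dominates (1) and its joint-decoding (noisy network coding) form. It also dominates [3, Theorem 7], as we check in Section 2.

Let $\bar R_k(R_0)$ be $1/k$ times (2) for the $k$-fold product channel with link rate $kR_0$.

**Theorem 1.** *Let $n\ge m\ge2$ be integers with $m$ even. Let $X\in\{0,1\}$, let $S$ be uniform on $\mathbb Z_{2n}$, and let*
$$
Y=X+S+N\pmod{2n},
$$
*where $N+m/2\sim\mathrm{Binomial}(m,\frac12)$ is independent noise. Then $C_0=0$, and*
$$
\bar R_k(R_0)\le\frac{2^k}{m+2^k}\,R_0\qquad\text{for all }k\ge1,\ R_0\ge0,
$$
*whereas*
$$
C(R_0)\ge\Big(1-h_2\big(\tfrac12\sqrt{m/n}\big)\Big)R_0\qquad\text{for }R_0\le\frac{\ln2}{n}.
$$

For example, take $m=4$, $n=100$ and $R_0=0.01$ bit. The conjectured capacity is at most $R_0/3$, but the true capacity exceeds $0.53R_0$. **The conjecture is therefore false.**

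With $n=m^2$ and $m\to\infty$, the two coefficients tend to $0$ and $1$ for every fixed $k$. This is the largest separation the cut-set bound allows.

The failure is not confined to small rates.

**Theorem 2.** *For every $\eta>0$ there are a finite state channel and a rate $R_0$ such that*
$$
C(R_0)\ge C_0+1/\eta\qquad\text{and}\qquad \bar R(R_0/\eta)\le C_0+\eta .
$$

The same method determines the initial slope in Cover's problem.

**Theorem 3.** *Consider a symmetric channel with $C_0>0$. Suppose $W$ is either finite with all entries positive, or the additive white Gaussian noise channel with an average power constraint. Then*
$$
\lim_{R_0\downarrow0}\frac{C(R_0)-C_0}{R_0}=1.
$$
*In the finite case, put $\lambda=\min_{s,x,x'}W(s|x)/W(s|x')>0$. Then*
$$
\bar R_k(R_0)\le C_0+(1-\lambda^k)R_0 .
$$
*Hence, for every $k$, we have $\bar R_k(R_0)<C(R_0)$ for all sufficiently small $R_0>0$.*

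For comparison, at signal-to-noise ratio $P$ the usual Gaussian evaluation of (1) has initial slope $P/(2P+1)<1/2$.

## 2. The useful fraction of a description

To cover joint decoding as well, we recall the principle of Wu and Xie [15] that optimal compressions can always be decoded before the message. They prove this for any number of relays by randomly erasing compressions that are too fine, extending a single-relay argument in [4]. They do not consider the Ahlswede–Han problem.

We use a quantitative form of their argument. Given $p(x)$ and $p(u|s)$, define the *gain* and the *waste*
$$
g=I(X;U|Y),\qquad w=I(S;U|X,Y).
$$
Since $U-S-(X,Y)$ is a Markov chain, the description costs $I(S;U|Y)=g+w$. Erasing $U$ with probability $1-\theta$ multiplies both $g$ and $w$ by $\theta$. Correspondingly, when $g+w>0$,
$$
\min\{g,R_0-w\}\le\frac{g}{g+w}\,R_0.\tag{3}
$$
This is immediate if $g+w\le R_0$. Otherwise, take $\theta=R_0/(g+w)<1$, so that $R_0-w\le R_0-\theta w=\theta g$.

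Thus one ratio controls both successive and joint decoding. We will show that this ratio is small, or bounded away from one, for all single-letter descriptions. We then construct descriptions of blocks for which it is much larger.

**Lemma 1.** *For a finite state or symmetric channel, suppose that $g\le\mu(g+w)$ for all $p(x)$ and $p(u|s)$, where $\mu\ge 0$. Then $\bar R(R_0)\le C_0+\mu R_0$.*

*Proof.* In (2), $I(A;S)$ is zero for a state channel and equals $I(A;Y)$ for a symmetric channel. In both cases,
$$
I(A;S)+I(X;Y|A)\le I(X;Y)\le C_0 .
$$
The minimum in (2) is therefore at most $C_0+\min\{g,R_0-w\}$, where $g$ and $w$ are now averaged over $A$. The hypothesis survives averaging, and (3) finishes the proof. ∎

**Lemma 2.** *Suppose a choice of $(Q,X^n,U)$ for the $n$-fold product channel has $I(X^n;Y^n|Q)=nC_0-\ell$, and has gain $g>0$ and waste $w$ conditionally on $Q$. Then*
$$
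C(R_0)\ge C_0+\frac{g-\ell}{g+w}\,R_0\qquad\text{for }R_0\le\frac{g+w}{n}.
$$

*Proof.* By (1) for the product channel, rate $C_0+(g-\ell)/n$ is achievable with link rate $(g+w)/n$. Time-share this scheme with direct transmission. ∎

**Comparison with the Cover–El Gamal bound.** Realize the link as a separate channel $X_1\to Y_2$ of capacity $R_0$. The bound of [3, Theorem 7] maximizes the minimum of
$$
I(T;S|X_1,V)+I(X;Y,Y_2,U|X_1,T)
$$
and
$$
I(X,X_1;Y,Y_2)-I(S;U|X,X_1,Y,Y_2,T)
$$
over $p(v)p(t|v)p(x|t)p(x_1|v)p(u|s,x_1,t)$, subject to a further constraint.

Put $A=(V,T,X_1)$. Then $I(T;S|X_1,V)\le I(A;S)$ and $I(X,X_1;Y,Y_2)\le I(X;Y)+R_0$. The other two terms equal their counterparts in (2). So the bound is at most $\bar R$, even with its constraint removed.

## 3. Proof of Theorem 1

The noise is a sum of $m$ copies of a uniform input. A description of $S$ must help the receiver equally with each summand, so little of the help goes to the actual input. The following lemma makes this precise. It is a form of the concavity of entropy along a random walk [16].

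**Lemma 3.** *Let $S$ be uniform on a finite abelian group. Let $B,B_1,\dots,B_m$ be identically distributed, and put $N=B_1+\dots+B_m+N^\circ$. Assume that $B,B_1,\dots,B_m,N^\circ,X$ and the pair $(S,U)$ are mutually independent. Then*
$$
I(S;U\mid X,\,X+S+N)\ge m\,I(B;B+S+N\mid U).
$$

*Proof.* Put $T=S+N$. Since $S$ is uniform, $T$ is independent of $N$. The left side therefore equals
$$
I(S;U|T)=I(N;U|T)=I(N;U,T).
$$
By data processing, independence of the $B_j$, and symmetry,
$$
I(N;U,T)\ge I(B_1,\dots,B_m;U,T)\ge\sum_{j=1}^m I(B_j;U,T)=m\,I(B_1;T|U).
$$
Finally,
$$
I(B_1;T|U)\ge I(B_1;T+B|U)=I(B;T+B|U),
$$
by data processing and by exchanging $B_1$ with $B$. ∎

### The upper bound

The output is independent of the input, so $C_0=0$. Consider the $k$-fold product channel, whose group is $\mathbb Z_{2n}^k$. Its noise has the form required by Lemma 3, with $B$ uniform on $\{0,1\}^k$ and $N^\circ$ constant.

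Fix $p(u|s)$. For an input law $\nu$ on $\{0,1\}^k$, the gain is $g(\nu)=I(X;Y|U)$, because $X$ is independent of $Y$ and also independent of $U$. This function of $\nu$ is nonnegative and concave.

The uniform law can be written as $2^{-k}\nu+(1-2^{-k})\nu'$ for a probability law $\nu'$. Hence Lemma 3 gives
$$
g(\nu)\le2^k g(\text{uniform})\le\frac{2^k}{m}\,w.
$$
Lemma 1 now applies with $\mu=2^k/(m+2^k)$.

### The lower bound

The sender repeats a bit $X$ for $n$ channel uses. The relay and the receiver each add their observations, in the spirit of Körner and Marton [17]. Writing bars for sums over the block,
$$
\bar Y=nX+\bar S+\bar N\pmod{2n}.
$$

Let $b:\mathbb Z_{2n}\to\{0,1\}$ be the indicator of $\{n,\dots,2n-1\}$, so that $b(z+n)=b(z)\oplus1$. The relay sends the single bit $b(\bar S)$. The receiver computes
$$
b(\bar Y)\oplus b(\bar S)=X\oplus\big[b(\bar S+\bar N)\oplus b(\bar S)\big].
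$$

The bracket is independent of $X$. The sum $\bar S$ is uniform, and a unit shift changes $b(\bar S)$ with probability $1/n$. Also, $\bar N$ is independent of $\bar S$, with mean zero and variance $nm/4$. The bracket therefore equals one with probability at most
$$
\frac{\mathbb E|\bar N|}{n}\le\frac12\sqrt{\frac mn}\le\frac12.
$$

Each relay bit thus creates one use of a binary symmetric channel with at most this crossover probability. An outer code proves the claim at $R_0=(\ln2)/n$. Time-sharing proves it for smaller $R_0$. ∎

## 4. Proof of Theorem 2

A product of the channels above does not suffice, because a single-letter scheme could repeat its input across coordinates. We therefore add an output that occasionally reveals the whole input. This penalizes repetition across coordinates, but hardly penalizes repetition across time.

### The channel

For a large even integer $a$, set
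$$
n=a^2,\qquad m=a^{10},\qquad d=a^{11},\qquad M=10a^6,\qquad\varepsilon=a^{-8}.
$$
The input is $X\in\{0,1\}^d$, and $S$ is uniform on $\mathbb Z_M^d$.

The noise $N$ has independent coordinates. Each is the sum of a centered $\mathrm{Binomial}(m,\frac12)$ variable and an independent integer variable $\Gamma$ with $\Pr(\Gamma=z)\propto e^{-z^2/(2m)}$.

The output is $Y=(Y',\tilde X)$, where
$$
Y'=X+S+N\pmod M.
$$
Independently of everything else, $\tilde X$ equals $X$ with probability $\varepsilon$ and is erased otherwise. All channel alphabets are finite, and $C_0=\varepsilon d\ln2$.

We need a bound on the noise variance. By Poisson summation, the function $c\mapsto\sum_z e^{-(z-c)^2/(2m)}$ has positive Fourier coefficients, so it is largest at $c=0$. Completing the square gives $\mathbb E e^{t\Gamma}\le e^{mt^2/2}$, and hence $\operatorname{Var}\Gamma\le m$. Each coordinate of $N$ is therefore symmetric, with variance at most $5m/4$.

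### The upper bound

Fix $p(x)$ and $p(u|s)$, and let $B$ be independent and uniform on $\{0,1\}^d$. Let $r_u$ be the law of $B+S+N$ modulo $M$ given $U=u$. For $x\in\mathbb Z^d$, define
$$
\begin{aligned}
\phi(x)&=\sum_u p(u)\,D\big(P_{x+S+N|U=u}\,\big\|\,r_u\big)\\
&=-H(S+N|U)-\mathbb E\ln r_U(x+S+N).
\end{aligned}
$$
Then $\phi\ge0$. Mutual information is at most the average divergence from any reference law. Together with Lemma 3, this gives
$$
I(X;Y'|U)\le\mathbb E\phi(X),\qquad \mathbb E\phi(B)=I(B;B+S+N|U)\le\frac wm.\tag{4}
$$
Here we used $w=I(S;U|X,Y)=I(S;U|X,Y')$.

Next we compare $\phi$ at nearby points. The use of smoothing together with a transport inequality is inspired by [18]. Let $\gamma$ be the law of $d$ independent copies of $\Gamma$. For all $z,\Delta\in\mathbb Z^d$,
$$
\gamma(z+\Delta)\gamma(z-\Delta)=e^{-\|\Delta\|^2/m}\gamma(z)^2.
$$
We can write $r_u(y)=\sum_z\gamma(z)f_u(y-z)$ with $f_u$ nonnegative and periodic. Then $r_u(y\pm\Delta)=\sum_z\gamma(z\pm\Delta)f_u(y-z)$, and Cauchy–Schwarz gives
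$$
r_u(y+\Delta)\,r_u(y-\Delta)\ge e^{-\|\Delta\|^2/m}\,r_u(y)^2.
$$
Consequently $\phi(b+\Delta)+\phi(b-\Delta)\le2\phi(b)+\|\Delta\|^2/m$. Since $\phi\ge0$,
$$
\phi(x)\le2\phi(b)+\frac{\|x-b\|^2}{m}\qquad\text{for all }x,b\in\mathbb Z^d.\tag{5}
$$

Put $D=d\ln2-H(X)$. Marton's transport inequality [19] states that $X$ and a uniform $B$ can be coupled with expected Hamming distance at most $\sqrt{dD/2}$. Averaging (5) over this coupling and using (4), we get
$$
I(X;Y'|U)\le\frac{2w}{m}+\frac1m\sqrt{\frac{dD}{2}}.
$$
It follows that
$$
\begin{aligned}
I(X;Y,U)&=\varepsilon H(X)+(1-\varepsilon)I(X;Y'|U)\\
&\le C_0+\frac{2w}{m}+\frac1m\sqrt{\frac{dD}{2}}-\varepsilon D\\
&\le C_0+\frac{2w}{m}+\frac{d}{8\varepsilon m^2}.
\end{aligned}
$$

Now consider (2) at link rate $r$. We have $I(A;S)=0$, and the last inequality can be averaged over $A$. If the average waste exceeds $r$, the second term of (2) is below $C_0$. Otherwise the inequality bounds the first term. Hence
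$$
\bar R(r)\le C_0+\frac{2r}{m}+\frac{d}{8\varepsilon m^2}=C_0+\frac{2r}{a^{10}}+\frac1{8a}.\tag{6}
$$

### The lower bound

Repeat a uniform $X$ for $n$ uses. Let $\bar S$, $\bar N$ and $\bar Y'$ be the block sums, and put $\omega=2\pi/M$.

For each coordinate $j$, the description contains a random sign $U_j$ with mean $\cos(\omega\bar S_j)$. The receiver generates a random sign $Z_j$ with mean $\sin(\omega(\bar Y'_j-n/2))$. All these randomizations are independent.

Averaging over the uniform $\bar S_j$ and using the symmetry of $\bar N_j$, we obtain
$$
\mathbb E[U_jZ_j|X_j]=(2X_j-1)\beta,\qquad \beta=\tfrac12\sin(\pi n/M)\,\mathbb E\cos(\omega\bar N_j).
$$
Since $M^2=100nm$,
$$
\mathbb E\cos(\omega\bar N_j)\ge1-\frac{\omega^2}{2}\cdot\frac{5nm}{4}=1-\frac{\pi^2}{40}>\frac34.
$$
Also $\sin(\pi n/M)\ge2n/M$, so $\beta\ge3n/(4M)$. Pinsker's inequality gives
$$
I(X_j;U_jZ_j)\ge\frac{\beta^2}{2}\ge\frac{n}{400m}.
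$$

The coordinates are independent, and $X$ is revealed at least once with probability $1-(1-\varepsilon)^n$. Therefore
$$
I(X;Y^n,U)\ge\big(1-(1-\varepsilon)^n\big)d\ln2+(1-\varepsilon)^n\frac{dn}{400m}.
$$
The description costs at most $H(U)\le d\ln2$. Apply (1) to the $n$-fold product, with link rate $R_0=(d/n)\ln2=a^9\ln2$ per original channel use. This gives
$$
\begin{aligned}
C(R_0)&\ge C_0-\frac{n\varepsilon^2d\ln2}{2}+(1-n\varepsilon)\frac{d}{400m}\\
&\ge C_0-a^{-3}+(1-a^{-6})\frac a{400}.
\end{aligned}
$$
Meanwhile, (6) gives
$$
\bar R(R_0/\eta)\le C_0+\frac{2\ln2}{\eta a}+\frac1{8a}.
$$
Taking $a$ large proves the theorem. ∎

## 5. Proof of Theorem 3

### The finite-letter bound

Consider the $k$-fold product and condition on $Y=y$. The input then has some law $\nu$, the channel from $X$ to $S$ is still $W^{\otimes k}$, and $X-S-U$ is a Markov chain.

Bayes' rule gives $p(x|s,y)\ge\lambda^k\nu(x)$. The reverse channel from $S$ to $X$ is thus a mixture that gives weight $\lambda^k$ to a channel ignoring its input. By convexity and data processing,
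$$
I(X;U|Y=y)\le(1-\lambda^k)\,I(S;U|Y=y).
$$
Average over $y$ and apply Lemma 1.

### The slope

The cut-set bound shows that the slope is at most one. For the reverse inequality, we use an inner code slightly above capacity. The relay erases its description except on the rare blocks that it can decode.

**Construction.** Let $\nu$ be a capacity-achieving input law, with output law $\pi$. Put $\imath(x;y)=\ln\big(W(y|x)/\pi(y)\big)$.

The variables $\imath(X;Y)$ and $\imath(X;S)$ have mean $C_0$ and a common finite variance $v$. Moreover, $\mathbb E\operatorname{Var}(\imath(X;Y)|X)>0$. This is clear in the Gaussian case. In the finite case, equality to zero and positivity of $W$ would force $W(\cdot|x)=\pi$ on the support of $\nu$, contradicting $C_0>0$. Hence $v>0$. Since the two variables are conditionally i.i.d. given $X$, their correlation is
$$
\rho=\operatorname{Var}\big(\mathbb E[\imath(X;Y)|X]\big)/v\in[0,1).
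$$

Fix $t>0$ with $c_t:=(1-\rho)t^2-1>1$. Let
$$
K=\big\lceil e^{nC_0+t\sqrt{nv}}\big\rceil,\qquad L=\ln K.
$$
The time-sharing variable $Q$ is a codebook of $K$ independent words $X^n(j)\sim\nu^{\otimes n}$. Send $X^n=X^n(J)$ with $J$ uniform. Extend $\imath$ additively to blocks, and write $\imath_Y=\imath(X^n;Y^n)$ and $\imath_S=\imath(X^n;S^n)$.

The relay sets $U=j$ if $j$ is the unique index with
$$
\imath(X^n(j);S^n)\ge L+2\ln n.
$$
Otherwise it sets $U=\mathsf e$, an erasure.

Let $\mathcal E$ be the event that $J$ passes this test, and let $\mathcal F$ be the event that some other index passes. An independent codeword satisfies $\mathbb Ee^{\imath}=1$. Markov's inequality and a union bound therefore give $\Pr(\mathcal F)\le n^{-2}$.

We estimate $w$, $\ell$ and $g$ in Lemma 2 as $n\to\infty$. Given $Q$, the outputs depend on $J$ only through $X^n$, so we may replace $X^n$ by $J$ in these quantities.

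**Waste.** Outside $\mathcal F$, we have $U\in\{J,\mathsf e\}$. Hence
$$
w\le H(U|J)\le\ln3+Ln^{-2}=O(1).\tag{7}
$$

**Loss.** Put
$$
\Lambda=\ln\frac{p(Y^n|Q)}{\pi^{\otimes n}(Y^n)}=\ln\Big(\frac1K\sum_{j}e^{\imath(X^n(j);Y^n)}\Big).
$$
Then $\ell=\mathbb E\Lambda$. Apply Jensen's inequality over the unsent codewords, as in the standard soft-covering argument [20]. This gives
$$
\ell\le\mathbb E\ln(1+e^{\imath_Y-L})\le\mathbb E(\imath_Y-L)^++\ln2.\tag{8}
$$
We will also use $\mathbb E(-\Lambda)^+\le\mathbb Ee^{-\Lambda}\le1$.

**Gain.** Let
$$
h=-\ln p(J|Y^n,Q)=L-\imath_Y+\Lambda\ge0,
$$
so that $\mathbb Eh=H(J|Y^n,Q)$.

We bound $H(J|U,Y^n,Q)$ by the cross-entropy of a trial law for $J$. When $U=\mathsf e$, use $p(\cdot|Y^n,Q)$. Otherwise, use the equal mixture of the uniform law and the point mass at $U$. We obtain
$$
H(J|U,Y^n,Q)\le\mathbb E[h\mathbf 1_{U=\mathsf e}]+\ln2+Ln^{-2}.
$$
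Since $U\ne\mathsf e$ on $\mathcal E\setminus\mathcal F$, and $h\ge0$,
$$
g\ge\mathbb E[h\mathbf 1_{\mathcal E\setminus\mathcal F}]-O(1)\ge\mathbb E[(L-\imath_Y)\mathbf 1_{\mathcal E}]-O(1).\tag{9}
$$
The last step uses $\mathbb E(-\Lambda)^+\le1$ and the Cauchy–Schwarz bound $\mathbb E[|L-\imath_Y|\mathbf 1_{\mathcal F}]=O(n^{-1/2})$.

**The limit.** By the central limit theorem,
$$
\frac{(\imath_Y-nC_0,\ \imath_S-nC_0)}{\sqrt{nv}}\ \Longrightarrow\ (G_1,G_2),
$$
a pair of standard normal variables with correlation $\rho$. The second moments are bounded, so the normalized expectations in (8) and (9) converge as well.

Put $\tau=\Pr(G_2\ge t)$ and $\psi=\mathbb E(G_2-t)^+>0$. The usual Gaussian tail bound gives
$$
\psi=\int_t^\infty\Pr(G_2\ge u)\,du\le\int_t^\infty\frac{e^{-u^2/2}}{u\sqrt{2\pi}}\,du\le\frac\tau t.
$$
From (8), $\limsup\ell/\sqrt{nv}\le\psi$. From (9),
$$
\liminf\frac g{\sqrt{nv}}\ge\mathbb E[(t-G_1)\mathbf 1_{G_2\ge t}]=(1-\rho)t\tau-\rho\psi\ge c_t\psi.
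$$
Together with (7), these estimates give
$$
\liminf_{n\to\infty}\frac{g-\ell}{g+w}\ge1-\frac1{c_t}.
$$
Choose $t$ large and then $n$ large. Lemma 2 shows that the lower limit of $(C(R_0)-C_0)/R_0$ is at least one.

**Lemma 2 in the Gaussian case.** For a fixed codebook $q$, both $J$ and $U$ have finite alphabets. Slepian–Wolf binning conveys the descriptions at rate $H(U|Y^n,Q=q)$ per block. Random outer coding then achieves $I(J;Y^n,U|Q=q)$ per block.

Averaged over $Q$, these two rates are $g+w$ and $nC_0-\ell+g$, and the power is $P$. Time-sharing among finitely many codebooks approximates all three averages. Remaining silent for an arbitrarily small fraction of the time restores the power and link constraints. So Lemma 2 holds for this construction. ∎

## 6. What remains open

These results do not determine the capacity of a general state channel. In Theorem 1, the channel that defeats the $k$-letter formula depends on $k$, and I do not know whether one finite state channel defeats every $k$. In the Gaussian case, Theorem 3 gives the true slope but does not bound (1) over non-Gaussian inputs and descriptions.
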